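\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\baire}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\fr}{{}^\smallfrown}
\newcommand{\PI}{\mathbf{\Pi}^1_1}
\newcommand{\SI}{\mathbf{\Sigma}^1_2}
\newcommand{\ecsp}{\mathrm{ECSP}_B}
\newcommand{\maj}{\operatorname{maj}}
\newcommand{\nand}{\mathrm{NAND}}
\newcommand{\orr}{\mathrm{OR}}

\title{The complexity of Borel matchings and edge CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the set of Borel graphs with a Borel perfect matching is $\SI$-complete, even among regular bipartite forests. More generally, we classify the Borel versions of all Boolean constraint satisfaction problems in which each variable occurs exactly twice. Such a problem is $\PI$ if its relations are all preserved by one of the constants, $\wedge$, $\vee$, or majority. Otherwise it is $\SI$-complete, already on forests. We also prove $\SI$-completeness for Borel balanced orientations and for Borel equidecomposability of bounded subsets of $\R^n$. Finally, we answer a question of Thornton by giving an NP-complete local problem whose Borel version is $\PI$.
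\end{abstract}

\section{Introduction}

Many of the most studied problems in Borel combinatorics ask us to label the edges of a graph so that the labels around each vertex satisfy a prescribed relation. For example, with labels $0$ and $1$:
\begin{enumerate}
\item If each vertex must see exactly one $1$, a solution is a perfect matching.
\item If labels record agreement with a reference orientation, we can ask for a \textbf{sinkless} orientation (every vertex has an outgoing edge) or a \textbf{balanced} one (indegree equals outdegree everywhere).
\item If each vertex prescribes the parity of its labels, we get a linear system over $\mathbb F_2$ with each variable in two equations.
\end{enumerate}
These are constraint satisfaction problems (CSPs) whose variables are edges and whose constraints are vertices. They are known as edge CSPs.

\begin{dfn}
Let $\D$ be a finite relational structure. An \textbf{edge instance} of $\D$ is a graph with, at each vertex $v$, an ordering of the edges at $v$ and a relation $R_v$ of $\D$ of arity $\deg(v)$. A \textbf{solution} labels the edges by elements of $\D$ so that the tuple at each $v$ lies in $R_v$. We write $\ecsp(\D)$ for the set of codes for Borel edge instances with a Borel solution.
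\end{dfn}

The theorems of Hall and Tutte say exactly when a locally finite graph has a perfect matching. Their Borel versions fail: Laczkovich \cite{Lac} for $d=2$ and Marks \cite{Marks} for all $d\geq 2$ found $d$-regular bipartite Borel graphs with no Borel perfect matching. One could still hope for a Borel matching theorem which counts such examples among its obstructions. Any theorem of this kind would bound the projective complexity of the problem, so a proof of $\SI$-completeness rules out all of them.

Todor\v cevi\'c and Vidny\'anszky \cite{TV} proved that Borel $3$-colorability is $\SI$-complete, and Brandt, Chang, Greb\'ik, Grunau, Rozho\v n, and Vidny\'anszky \cite{Hom} did the same for $d$-colorability of $d$-regular forests, $d\geq3$. Thornton \cite{Thornton} extended the first result to every CSP on the hard side of the CSP dichotomy. Greb\'ik and Vidny\'anszky \cite{GV} added linear equations over finite fields.

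These results do not reach matchings. Reductions between CSPs use one variable in many constraints (uncountably many in \cite{GV}), and matching constraints cannot copy a variable. In the finite setting this restriction changes the complexity: 1-in-3 SAT is NP-complete, while its edge version is perfect matching. See \cite{Feder, KKR} for the finite theory. Thornton asked for the complexity of balanced orientations and of local problems in general \cite[Section 4]{Thornton}, and settled edge $3$-coloring by adapting its NP-completeness proof. Cull \cite{Cull} recently proved an effectivization theorem for all local problems on $2$-regular forests. We show that the picture is very different from degree $3$ on.

\subsection{Results and problems}

\begin{thm}[See Corollaries \ref{cor:matching} and \ref{cor:balanced}]\label{thm:matching intro}
The following are $\SI$-complete:
\begin{enumerate}
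\item for each $d\geq 3$, the set of $d$-regular Borel bipartite forests with a Borel perfect matching;
\item for each even $d\geq 4$, the set of $d$-regular Borel forests with a Borel balanced orientation.
\end{enumerate}
\end{thm}

So the failure of either property cannot be characterized by the existence of a Borel obstruction, such as a Borel embedding of a graph from some countable list. Our second theorem covers every Boolean edge CSP. We do not assume that the relations are symmetric or that constants are available. Recall that a \textbf{polymorphism} of $\D$ is an operation which, applied coordinatewise, preserves each relation of $\D$.

\begin{thm}[See Theorem \ref{thm:dichotomy}]\label{thm:dichotomy intro}
Let $\D$ be a finite structure on $\{0,1\}$. If one of $0$, $1$, $\wedge$, $\vee$, $\maj$ is a polymorphism of $\D$, then $\ecsp(\D)$ is $\PI$. Otherwise $\ecsp(\D)$ is $\SI$-complete, even restricted to forests.
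\end{thm}

The first half is due to Thornton. The dividing line is the one that \cite{Thornton} and \cite{GV} give for unrestricted Boolean instances. Thus, unlike in the finite case, limiting each variable to two constraints never makes a Boolean Borel CSP easier.

Equidecomposition is a major application of matchings. Two Borel sets $A,B\subseteq\R^n$ are \textbf{Borel equidecomposable} if $A$ can be cut into finitely many Borel pieces which can be moved by isometries to partition $B$. Marks and Unger \cite{MU} gave a sufficient condition which applies to the disk and the square. For general sets there is no criterion simpler than the definition.

\begin{thm}[See Theorem \ref{thm:equi}]\label{thm:equi intro}
For each $n\geq 1$, the set of Borel equidecomposable pairs of bounded Borel subsets of $\R^n$ is $\SI$-complete. The same holds if only translations are allowed.
\end{thm}

Thornton asked whether every NP-complete local problem has a $\SI$-complete Borel version \cite[Problem 4.10]{Thornton}. For Boolean edge CSPs the answer is yes if P$\neq$NP, since each polymorphism in Theorem \ref{thm:dichotomy intro} puts the finite problem in P. In general it is no.

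\begin{prop}[See Proposition \ref{prop:local}]\label{prop:local intro}
There is an NP-complete local problem whose Borel version is $\PI$.
\end{prop}

Theorems \ref{thm:matching intro} and \ref{thm:dichotomy intro} come from one construction. A tree $T$ on $\N$, viewed as a graph, has a sinkless orientation if and only if it has a branch. To bring the degree down to $3$, we replace each node of $T$ by a Borel family of lines which has no Borel sinkless orientation of its own, and we join lines from adjacent nodes in all possible ways. The lines act as an infinite disjunction, and a determinacy argument takes the place of copying variables. The use of infinite gadgets is inspired by \cite{GV}, and the games are those of Marks \cite{Marks}.

A game has only two outcomes, so it can fix the value of a Boolean variable but not of a larger one. This leaves the following open.

\begin{prb}
Is $\ecsp(\D)$ either $\PI$ or $\SI$-complete for every finite $\D$? What happens for the equations $x+y+z=c$ over $\mathbb F_3$?
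\end{prb}

The sets we build for Theorem \ref{thm:equi intro} are very sparse subsets of a line segment.

\begin{prb}
Is Borel equidecomposability $\SI$-complete for compact sets?
\end{prb}

\subsection{Outline of paper}

Section \ref{section:background} collects two tools, one for solving instances and one for proving hardness. Section \ref{section:amalgams} defines the gluing operation and proves the determinacy lemma. Sections \ref{section:matchings}, \ref{section:boolean}, and \ref{section:equi} prove Theorems \ref{thm:matching intro}, \ref{thm:dichotomy intro}, and \ref{thm:equi intro}. Section \ref{section:local} proves Proposition \ref{prop:local intro}.

\subsection{Notation and convention}

Borel graphs are locally finite, and a forest is a graph with no cycles. We use the Lusin--Novikov theorem and a fixed Borel linear order to make local choices without comment. Write $\baire=\N^\N$. A tree on $\N$ is a nonempty subset $T$ of $\N^{<\N}$ closed under initial segments, and $[T]$ is its set of infinite branches.

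A family $(G_z)_{z\in Z}$ of graphs, instances, or sets is \textbf{Borel} if its members are the sections of a single Borel object. In that case $\bigsqcup_z G_z$ is Borel. Each property in this paper is $\SI$ in the codes by counting quantifiers. To prove completeness we give, for each $\SI$ set $S\subseteq\baire$, a Borel family $(G_z)_{z\in\baire}$ such that $G_z$ has the property exactly when $z\in S$.

\section{Background on solutions and hardness}\label{section:background}

Most of our solutions are built by recursion along a one-ended function, a technique from \cite{CMT}.

\begin{dfn}
A \textbf{one-ended function} on a graph is a map $f$ which sends each vertex to a neighbor and has no \textbf{backward sequence}, i.e.\ no $v_0,v_1,\dots$ with $f(v_{i+1})=v_i$ for all $i$.

A relation $R\subseteq\{0,1\}^k$ is \textbf{flexible} if every assignment to any $k-1$ coordinates extends to a tuple in $R$.
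\end{dfn}

If $f$ is one-ended then $f(f(v))\neq v$, so the edges $\{v,f(v)\}$ are distinct. In particular $f$ gives a sinkless orientation.

\begin{lem}\label{lem:flexible}
A Borel edge instance with flexible relations has a Borel solution if its graph has a Borel one-ended function.
\end{lem}
\begin{proof}
By K\H onig's lemma, each $v$ has a height, the largest $n$ with $v$ in the range of $f^n$. Label by $0$ all edges not of the form $\{v,f(v)\}$. By recursion on height, label $\{v,f(v)\}$ so as to satisfy $R_v$. This is possible because the other edges at $v$ are already labeled.
\end{proof}

The next lemma is a form of the general hardness theorem of Todor\v cevi\'c and Vidny\'anszky \cite{TV}. We need the positive case to supply branches and not only solutions, so we include a proof.

\begin{lem}\label{lem:amplify}
Let $(G_T)$ be a Borel family of graphs indexed by trees on $\N$, such that $G_T$ has no Borel sinkless orientation when $T$ is well-founded. For every $\SI$ set $S\subseteq\baire$ there is a Borel map $(z,t)\mapsto T_{z,t}$ on $\baire^2$ such that:
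\begin{enumerate}
\item if $z\in S$, there is a Borel map $t\mapsto b_t$ with $b_t\in[T_{z,t}]$ for all $t$;
\item if $z\notin S$, then $\bigsqcup_t G_{T_{z,t}}$ has no Borel sinkless orientation.
\end{enumerate}
\end{lem}
\begin{proof}
Say the vertices of the $G_T$ lie in $X$. Call $(t,T)$ \emph{good} if $t$ codes a Borel set $B\subseteq\baire\times X^2$ whose section $B_t$ is a sinkless orientation of $G_T$. This is a $\PI$ condition, so there is a continuous map $C$ into trees with $C(t,T)$ well-founded iff $(t,T)$ is good. Also fix a continuous map $U$ into trees such that $z\in S$ iff $U(z,y)$ is well-founded for some $y$.

Identify $\baire$ with the space of pairs $b=(y,e)$, where $y\in\baire$ and $e:\N^{<\N}\to\N^{<\N}$. Let $K(z,t,T,b)$ say that $e$ restricts to a strictly monotone map from $U(z,y)$ into $C(t,T)$. This is a closed condition. We first arrange that
\[b\in[T_{z,t}]\iff K(z,t,T_{z,t},b).\]
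Let $c\mapsto R_c$ be a continuous surjection from $\baire$ onto the trees on $\N^4$. Let $T(c,z,t)$ be the set of $s$ with $(c|n,z|n,t|n,s)\in R_c$, where $n=|s|$. This depends continuously on $(c,z,t)$. So $\{(c,z,t,b):K(z,t,T(c,z,t),b)\}$ is closed and equals $[R_{c_0}]$ for some $c_0$. Then $T_{z,t}=T(c_0,z,t)$ works.

Suppose $(t,T_{z,t})$ is good. Then $G_{T_{z,t}}$ has a Borel sinkless orientation, so $T_{z,t}$ has a branch $(y,e)$. Hence
\begin{equation}\label{eq:rank}
U(z,y)\text{ is well-founded, of rank at most that of }C(t,T_{z,t}).
\end{equation}
In particular $z\in S$. If $t$ codes a sinkless orientation of the whole disjoint union, then $(t,T_{z,t})$ is good. This proves (2).

For (1), fix $y$ with $U=U(z,y)$ well-founded of least possible rank. Give rank $\infty$ to nodes which extend to branches. By \eqref{eq:rank}, for every $t$ the rank of $C_t=C(t,T_{z,t})$ is at least that of $U$. Set $e_t(\emptyset)=\emptyset$. For $s\fr n\in U$, let $e_t(s\fr n)$ be the first child of $e_t(s)$ in $C_t$ whose rank is at least that of $s\fr n$ in $U$. Off $U$ let $e_t$ take the value $\emptyset$. Having rank at least a fixed countable ordinal is a Borel condition, so $b_t=(y,e_t)$ is Borel in $t$.
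\end{proof}

\section{Free amalgams}\label{section:amalgams}

Here we describe how to glue Borel forests together along the pattern of a countable tree.

\begin{dfn}
Let $Q$ be a countable connected acyclic graph, not necessarily locally finite. A \textbf{forest over $Q$} is a Borel forest $Y=\bigsqcup_{q\in Q}Y_q$ with a Borel set $P$ of dangling half-edges, called \textbf{ports}, finitely many at each vertex. Vertices of $Y_q$ have \textbf{type} $q$. Each port of $Y_q$ is assigned, in a Borel way, a \textbf{target} which is a neighbor of $q$ in $Q$. Write $P_{q,r}$ for the set of ports of $Y_q$ with target $r$.

A \textbf{configuration} is a connected acyclic graph built from copies of components of $Y$ by joining all their ports in pairs, with ports in $P_{q,r}$ joined to ports in $P_{r,q}$. The new edges are called \textbf{links}.
\end{dfn}

We code configurations as follows. For a vertex or port $a$ of $Y$, list the ports other than $a$ in the component of $a$ as $p_0(a),p_1(a),\dots$, without repetition and in a Borel way. A configuration with a root vertex is coded by a function $x$ on a subtree of $\N^{<\N}$. Here $x(\emptyset)\in Y$ is the root, and $x(s\fr i)\in P$ is the port joined to $p_i(x(s))$ in the copy reached at $s$. Two rooted configurations have the same code iff they are isomorphic over $Y$.

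The codes form a standard Borel space $\widehat Y$. Moving the root across an edge is a Borel operation, and it makes $\widehat Y$ a Borel multigraph without loops. Put $\pi(x)=x(\emptyset)$. The edges at $x$ correspond bijectively to the edges and ports at $\pi(x)$. A \textbf{piece} is a component of $\widehat Y$ with the links removed. Since $Y$ is a forest, $\pi$ maps each piece isomorphically onto a component of $Y$. Configurations with symmetries give rise to cycles in $\widehat Y$, possibly of length two, and we discard them.

\begin{dfn}
The \textbf{free amalgam} $Y^*$ is the union of the acyclic components of $\widehat Y$.
\end{dfn}

This construction sends Borel families to Borel families. The following lemma adapts the main lemma of Marks \cite[Lemma 2.1]{Marks} from free products of groups to our setting. The treatment of cycles also follows \cite{Marks}.

\begin{lem}\label{lem:sink}
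Suppose $Q$ contains no infinite path and $P_{q,r}\neq\emptyset$ for all adjacent $q,r$. For every Borel orientation of the links of $Y^*$, there are $q\in Q$ and a Borel graph homomorphism $\iota:Y_q\to Y^*$ such that $\pi\circ\iota$ is the identity and every link at a vertex of $\iota(Y_q)$ points toward that vertex.
\end{lem}
\begin{proof}
First extend the orientation to $\widehat Y$ so that every piece outside $Y^*$ has an outgoing link. Take a maximal Borel family of vertex-disjoint cycles \cite[Lemma 7.3]{KM} and orient the links on each of them cyclically. Pieces are acyclic, so a piece which meets a chosen cycle now has an outgoing link. Direct each remaining link toward the piece which is fewer links away from the chosen cycles, breaking ties by the Borel order.

Next we define a game for each edge $\{q,r\}$ of $Q$. A \emph{$(q,r)$-half} is like a configuration, except that one port, from $P_{q,r}$, is left unjoined. It is coded as above, with $x(\emptyset)$ equal to that port. Assume $P\subseteq\baire$, and fix a default element of each $P_{q',r'}$. Then every $u:\N^{<\N}\to\baire$ \emph{describes} a $(q,r)$-half in a Borel way: by recursion on $s$, let $x(s)$ be $u(s)$ if this lies in the required set $P_{q',r'}$, and the default otherwise.

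Enumerate $\N^{<\N}\times\N$ as $(s_m,k_m)_{m\in\N}$ so that $(s,k)$ always precedes $(i\fr s,k)$. The players, called $q$ and $r$, build functions $u,w:\N^{<\N}\to\baire$. In round $m$ they announce $u(s_m)(k_m)$ and $w(s_m)(k_m)$, in some fixed order. Joining the $(q,r)$-half described by $u$ to the $(r,q)$-half described by $w$ gives a link of $\widehat Y$. A player wins if this link points away from their half.

By Borel determinacy \cite{Martin}, one player has a winning strategy. Direct each edge of $Q$ away from its winner. Since $Q$ has no cycles or infinite paths, some $q$ has no outgoing edge. For each neighbor $r$ of $q$, fix a winning strategy $\tau_r$ for $r$ against $q$.

We now play one game at every port $p$ of $Y_q$ simultaneously. If $p$ has target $r$, let $w_p$ be the response of $\tau_r$ to $u_p$, where
\[u_p(\emptyset)=p,\qquad u_p(i\fr s)=w_{p_i(p)}(s).\]
If $p_i(p)$ does not exist, let $u_p(i\fr s)$ be the zero sequence. Move $m$ of $u_p$ depends only on $p$ and on moves before round $m$ in other games. Move $m$ of $w_p$ depends only on the moves of $u_p$ up to round $m$. So the plays are well defined by recursion on $m$, and they are Borel in $p$.

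For $v\in Y_q$, attach to each port $p$ in the component of $v$ the half described by $w_p$. Let $\iota(v)$ be the resulting configuration, rooted at $v$. The half on the central side of the link at $p$ is the one described by $u_p$. Since $\tau_r$ wins, this link points toward the central piece. So that piece has no outgoing link, and by the first paragraph it lies in $Y^*$.
\end{proof}

\section{Matchings and orientations}\label{section:matchings}

Our infinite gadget is a standard example, similar to the one in \cite{Lac}.

\begin{lem}\label{lem:line}
There is a $2$-regular Borel forest $L$ with no Borel sinkless orientation, and a Borel partition of its vertices into sets $I_{-1},I_0,I_1,\dots$, each of which meets every component infinitely often in both directions.
\end{lem}
\begin{proof}
Fix an irrational $\alpha$. On $\{x\in\R/\Z:2x\notin\Z\alpha\}$, join $x$ to $-x$ and to $\alpha-x$. These two reflections generate a free action of the infinite dihedral group, so the components are lines. Let the $I_n$ come from a partition of the circle into arcs of positive length. They are as required because half-orbits of the rotation by $\alpha$ are dense.

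Given a Borel sinkless orientation, let $A$ be the set of $x$ whose edge to $-x$ is outgoing. If $x\in A$, then $-x$ must point to $x+\alpha$, and so $x+\alpha\in A$. By ergodicity $A$ is null or conull. But $-A$ is the complement of $A$.
\end{proof}

\begin{thm}\label{thm:gap}
For every $d\geq3$ and every $\SI$ set $S\subseteq\baire$, there is a Borel family $(G_z)$ of $d$-regular forests such that:
\begin{enumerate}
\item if $z\in S$, then $G_z$ has a Borel one-ended function;
\item if $z\notin S$, then $G_z$ has no Borel sinkless orientation.
\end{enumerate}
\end{thm}
\begin{proof}
Given a tree $T$ on $\N$, let $Q$ be the graph of $T$ with an extra node $*$ as the parent of $\emptyset$. Let each $Y_q$ be a copy of $L$ with $d-2$ ports at every vertex. For $q\in T$, the ports at a vertex in $I_n$ have target $q\fr n$ if $n\geq 0$ and $q\fr n\in T$. Otherwise their target is the parent of $q$. All ports of $Y_*$ have target $\emptyset$. Put $G_T=Y^*$. This is a Borel family of $d$-regular forests.

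Suppose $T$ is well-founded and $G_T$ has a Borel sinkless orientation. Lemma \ref{lem:sink} gives a Borel copy of $L$ all of whose links point inward. The orientation is then sinkless on this copy, contradicting Lemma \ref{lem:line}.

By Lemma \ref{lem:amplify}, it remains to define a one-ended function on $G_T$ from a branch $b\in[T]$, in a way that is Borel in $T$, $b$, and the vertex. For $q\in Q$, let $q^+$ be the next node on the unique infinite path from $q$ which eventually follows $b$. Call a vertex of type $q$ an \emph{exit} if its ports have target $q^+$. Every piece has infinitely many exits in both directions. Let $f$ move each exit across its first link, and move every other vertex one step along its piece toward a nearest exit.

A forward orbit of $f$ crosses infinitely many links, each from some type $q$ to $q^+$, so its types are eventually on $b$. A backward sequence also crosses infinitely many links, because the gaps between exits are finite. Each crossing is from some $q^+$ to $q$, so its types are eventually off $b$.

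Backward sequences may exist if $T$ has other branches, and we remove them by reversing $f$ along them. Let $B$ be the set of vertices which have type off $b$ and begin a backward sequence for $f$. Each $v\in B$ has an $f$-preimage in $B$, and we let $g(v)$ be the least one. For $v\notin B$ put $g(v)=f(v)$. By K\H onig's lemma $B$ is Borel, so $g$ is too.

Suppose $v_0,v_1,\dots$ is a backward sequence for $g$. If $v_{i+1}\in B$, then $v_i\in B$ and $v_{i+1}=f(v_i)$. So if infinitely many terms are in $B$, the whole sequence is a forward orbit of $f$ with types off $b$, which is impossible. Otherwise a tail of the sequence is a backward sequence for $f$ which avoids $B$. Its types are eventually off $b$, which contradicts the definition of $B$. Thus $g$ is one-ended.
\end{proof}

In particular, having a Borel sinkless orientation and having a Borel one-ended function are both $\SI$-complete. In the next two proofs, \emph{hanging a tree} at $v$ means joining $v$ to the root of a new rooted tree in which every vertex has $d-1$ children.

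\begin{cor}\label{cor:matching}
For $d\geq3$, the set of $d$-regular Borel forests with a Borel perfect matching is $\SI$-complete. This remains true for forests given with a Borel bipartition.
\end{cor}
\begin{proof}
Given a $d$-regular forest $G$, subdivide each edge $e$ by a vertex $w_e$ and hang $d-2$ trees at $w_e$. The result $G'$ is a $d$-regular forest, and the parity of the distance to the vertices of $G$ is a Borel bipartition.

A perfect matching of $G'$ assigns to the vertices of $G$ distinct incident edges, so it gives a sinkless orientation of $G$. Conversely, given a Borel sinkless orientation, match each vertex of $G$ to $w_e$ for one outgoing edge $e$. The remaining vertices form rooted trees in which every vertex has a child, and we match these greedily from their roots. Now apply Theorem \ref{thm:gap}.
\end{proof}

\begin{cor}\label{cor:balanced}
For even $d\geq4$, the set of $d$-regular Borel forests with a Borel balanced orientation is $\SI$-complete.
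\end{cor}
\begin{proof}
Take $G_z$ from Theorem \ref{thm:gap} with degree $d/2+1$, and hang $d/2-1$ trees at each vertex. A balanced orientation of the result is sinkless on $G_z$. Conversely, being neither a sink nor a source is a flexible constraint. So for $z\in S$, Lemma \ref{lem:flexible} gives a Borel orientation of $G_z$ with all indegrees and outdegrees at most $d/2$. It extends outward through the trees to a balanced one.
\end{proof}

\section{Boolean edge CSPs}\label{section:boolean}

Fix a finite structure $\D$ on $\{0,1\}$. Primitive positive definitions may reuse variables, so we need a weaker closure operation.

\begin{dfn}
Let $\D^+$ be the least set of relations which contains those of $\D$ and is closed under permuting coordinates, projecting, and \textbf{joins}
\[(\exists w)\;R(\bar x,w)\wedge R'(w,\bar y).\]
All displayed variables are distinct, and all arities are positive.
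\end{dfn}

\begin{lem}\label{lem:gadgets}
If the Borel edge CSP of finitely many relations from $\D^+$ is $\SI$-complete on forests, then so is $\ecsp(\D)$.
\end{lem}
\begin{proof}
We remove one operation at a time. A permutation just reorders edges. A vertex carrying a join is replaced by two adjacent vertices. A vertex carrying a projection of $R$ is given the relation $R$ itself. At each omitted coordinate we attach a rooted tree of copies of $R$ in which every edge, including the attaching edge, occupies the same coordinate at both ends. Any tuple of $R$ at the original vertex extends to these trees by repeating it at every vertex. Each replacement preserves acyclicity and Borel families, and does not change whether there is a Borel solution.
\end{proof}

The constants $\{0\}$ and $\{1\}$ need not be in $\D^+$, but free amalgams can simulate them. Suppose $\X$ is an edge instance in which some coordinates are ports, divided into Borel sets $P^0$ and $P^1$. Write $\X[\alpha,\beta]$ for the problem of solving $\X$ with value $\alpha$ on all of $P^0$ and value $\beta$ on all of $P^1$.

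\begin{lem}\label{lem:constants}
Let $V$ and $W$ be nonempty relations with $\bar0\notin V$ and $\bar1\notin W$. To each acyclic Borel $\X$ as above we can assign an acyclic Borel edge instance $\X'$ without ports, using the relations of $\X$ along with $V$ and $W$, so that:
\begin{enumerate}
\item if all four $\X[\alpha,\beta]$ have Borel solutions, then so does $\X'$;
\item if $\X'$ has a Borel solution, then so does $\X[0,1]$.
\end{enumerate}
The assignment sends Borel families to Borel families.
\end{lem}
\begin{proof}
Let $k$ be the arity of $V$, and let $Q$ be the star with center $0$ and leaves $1,\dots,k$. Let $Y_0$ be a single vertex carrying $V$, whose $i$th coordinate is a port with target $i$. For $i\geq1$ let $Y_i$ be a copy of $\X$ in which the ports in $P^1$ have target $0$. Form the free amalgam, leaving the ports in $P^0$ unjoined, and pull back the relations along $\pi$. Write $Y^*[\alpha]$ for this instance with value $\alpha$ on the remaining ports.

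Suppose $\X[\alpha,0]$ and $\X[\alpha,1]$ have Borel solutions. Choose $a\in V$, use $a$ on $Y_0$, and use a solution of $\X[\alpha,a_i]$ on $Y_i$. Pulling back along $\pi$ solves $Y^*[\alpha]$.

Conversely, suppose $Y^*[\alpha]$ has a Borel solution. We claim that $\X[\alpha,1]$ has one. If $P^1$ is empty, then $Y^*$ is $k$ copies of $\X$ and this is clear. Otherwise, direct each link away from its type $0$ end if it has value $1$, and toward that end if not. Take $q$ and $\iota$ from Lemma \ref{lem:sink}. Since $\bar0\notin V$, we have $q\neq0$. So pulling back along $\iota$ solves $\X[\alpha,1]$.

To get $\X'$, repeat this construction with $Y^*$, its remaining ports, and $W$, exchanging the roles of the values $0$ and $1$.
\end{proof}

Now we find suitable relations in $\D^+$.

\begin{dfn}
A relation $R$ is \textbf{critical at $a$} if $a\notin R$ but $R$ contains every tuple which differs from $a$ in exactly one coordinate. Write $\orr_k=\{0,1\}^k\setminus\{\bar0\}$ and $\nand_k=\{0,1\}^k\setminus\{\bar1\}$.
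\end{dfn}

\begin{lem}\label{lem:critical}
Suppose none of $0,1,\wedge,\vee,\maj$ is a polymorphism of $\D$. Then $\D^+$ contains relations $V$ and $W$ of arity at least $3$ which are critical at $\bar0$ and $\bar1$ respectively. Moreover, one of the following holds:
\begin{enumerate}
\item $\D^+$ contains $\nand_l$ or $\orr_l$ for some $l\geq2$;
\item $\D^+$ contains flexible relations $N$ and $M$ of arity at least $3$, where $N$ omits a tuple beginning $1,1$ and $M$ omits a tuple beginning $0,0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $R$ be nonempty and $a\notin R$. If $I$ is a minimal set of coordinates such that $a|I$ is not in the projection of $R$ to $I$, then that projection is critical at $a|I$. So $R$ is a conjunction of clauses $x|I\neq a|I$ which come from critical projections.

Say $(i,j)$ \emph{occurs} if some relation in $\D^+$ is critical at a tuple with $i$ zeros and $j$ ones. Since neither constant is a polymorphism, some $(p,0)$ and $(0,n)$ occur with $p,n\geq1$. A clause whose omitted tuple has at most one zero is preserved by $\wedge$, so some $(i,j)$ occurs with $i\geq2$. Dually, one occurs with $j\geq2$. Clauses of length at most two are preserved by $\maj$, so one occurs with $i+j\geq3$.

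If $R$ is critical at $(a,1)$ and $R'$ is critical at $(0,b)$, then their join is critical at $(a,b)$. Applying this $j$ times, if $(i,j)$ occurs with $i+j\geq 2$ and $i+j(p-1)>0$, then $(i+j(p-1),0)$ occurs. Using a pair with $i\geq2$, we may therefore assume $p\geq2$. A pair with $i+j\geq3$ then gives $V$. We get $W$ dually.

Suppose (1) fails. We find $N$ using $V$, and $M$ is found dually using $W$. If $V$ is flexible, take $N=V$. Since $V$ is not an $\orr$ relation, it omits a tuple with at least two ones. If $V$ is not flexible, some proper projection of $V$ omits a tuple. Let $N$ be such a projection with a minimal set of coordinates. By minimality $N$ is flexible. As a proper projection of $V$, it contains every tuple with at most one $1$. So it omits a tuple with at least two ones. Its arity is at least $3$, since otherwise $N=\nand_2$. In both cases we finish by permuting coordinates.
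\end{proof}

\begin{thm}\label{thm:dichotomy}
If one of $0,1,\wedge,\vee,\maj$ is a polymorphism of $\D$, then $\ecsp(\D)$ is $\PI$. Otherwise it is $\SI$-complete, even restricted to forests.
\end{thm}
\begin{proof}
In the first case $\D$ has totally symmetric polymorphisms of all arities or a dual discriminator polymorphism. Thornton showed that then every $\Delta^1_1$ instance with a Borel solution has a $\Delta^1_1$ solution \cite[Theorems 5.2 and 6.2]{Thornton}. This relativizes and gives the $\PI$ bound.

In the second case take $V$ and $W$ from Lemma \ref{lem:critical}, and fix a $\SI$ set $S$. By Lemmas \ref{lem:gadgets} and \ref{lem:constants}, it suffices to find a Borel family of acyclic instances $\X_z$ with ports, over finitely many relations of $\D^+$, with two properties. If $z\in S$, then every $\X_z[\alpha,\beta]$ has a Borel solution. If $z\notin S$, then $\X_z[0,1]$ has none.

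Suppose (1) of Lemma \ref{lem:critical} holds. By symmetry assume $\nand_l\in\D^+$. Take $G_z$ from Theorem \ref{thm:gap} with degree the arity of $V$, and put $V$ at each vertex. Subdivide each edge by a vertex carrying $\nand_l$, whose other $l-2$ coordinates are ports in $P^1$. In a solution of $\X_z[0,1]$, each vertex of $G_z$ sees a $1$, and no edge of $G_z$ has a $1$ on both halves. This gives a sinkless orientation. Conversely, given a one-ended function $f$, put $1$ on the half of $\{v,f(v)\}$ next to $v$, and $0$ on all other halves. As $V$ is critical at $\bar0$, this solves every $\X_z[\alpha,\beta]$.

Suppose (2) holds, and fix the omitted tuples $(1,1,c,\dots)\notin N$ and $(0,0,\dots)\notin M$. To \emph{pin} a coordinate of $N$ or $M$ is to make it a port in $P^\epsilon$, where $\epsilon$ is the corresponding entry of the omitted tuple. Take $G_z$ of degree $3$. At each vertex put $N$, with its first three coordinates on the edges and the rest pinned. Give the three half-edges the \emph{signs} $1,1,c$. If an edge has sign $1$ at both ends, subdivide it by $M$, with all but the first two coordinates pinned. If it has sign $0$ at both ends, do the same with $N$. Leave the other edges alone.

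In a solution of $\X_z[0,1]$, say a vertex of $G_z$ \emph{claims} an edge if the value it sees there differs from the sign. Each vertex claims some edge. No edge is claimed at both ends: this would produce the omitted tuple at the subdividing vertex, or else a single value different from both $0$ and $1$. So we get a sinkless orientation.

Conversely, fixing some coordinates of a flexible relation to any values leaves a flexible relation on the others. A one-ended function $f$ on $G_z$ gives one on the subdivision: route $v\mapsto f(v)$ through the subdividing vertex if there is one, and send each unused subdividing vertex to either neighbor. So for $z\in S$, Lemma \ref{lem:flexible} solves every $\X_z[\alpha,\beta]$.
\end{proof}

We record two special cases. A \textbf{$J$-factor} of a graph is a spanning subgraph with all degrees in $J$.

\begin{cor}
Let $d\geq3$ and $\emptyset\neq J\subseteq\{1,\dots,d-1\}$. The set of $d$-regular Borel forests with a Borel $J$-factor is $\SI$-complete.
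\end{cor}
\begin{proof}
The relation $\sum_{i\leq d}x_i\in J$ contains no constant tuple. The meet of its tuples is $\bar0$ and their join is $\bar1$, so it is not preserved by $\wedge$ or $\vee$. A relation preserved by $\maj$ is determined by its binary projections. Since $d\geq3$, any tuple has two equal entries, so by symmetry this would put a constant tuple in the relation.
\end{proof}

The second strengthens the $\mathbb F_2$ case of \cite{GV}. It is immediate from Theorem \ref{thm:dichotomy}.

\begin{cor}
Borel solvability of linear systems over $\mathbb F_2$ is $\SI$-complete for acyclic systems with three variables in each equation and each variable in two equations.
\end{cor}

\section{Equidecompositions}\label{section:equi}

To draw forests inside orbits of translations, we need them to be hyperfinite. So we first prove a hyperfinite variant of Theorem \ref{thm:gap}, by a different argument.

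\begin{dfn}
A \textbf{leveling} of a Borel graph is a Borel assignment of positive integer levels to its edges such that, for each $n\geq0$, the spanning subgraph of edges of level at most $n$ has finite components. These components are the \textbf{$n$-clusters}.
\end{dfn}

A graph has a leveling iff it is hyperfinite. We use the following case of a lemma of Conley, Jackson, Marks, Seward, and Tucker-Drob.

\begin{thm}[{\cite[Lemma 1.3]{CJMST}}]
Let $\Gamma$ and $\Delta$ be copies of $\Z/5\Z$. There is a free Borel action of $\Gamma*\Delta$, with hyperfinite orbit equivalence relation, in which every Borel set either contains a $\Gamma$-orbit or is disjoint from a $\Delta$-orbit.
\end{thm}

Let $H$ be the graph whose vertices are the $\Gamma$-orbits and $\Delta$-orbits, with each point of the action serving as an edge between its two orbits. Then $H$ is a $5$-regular forest with a leveling. It has no Borel sinkless orientation, as we see by applying the theorem to the set of edges which point to their $\Gamma$-orbit.

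The next proof uses non-dominating sets, as in \cite{TV, FSV}. Write $\baire\times H$ for the disjoint union of copies of $H$ indexed by $\baire$.

\begin{thm}\label{thm:hyperfinite}
For every $\SI$ set $S\subseteq\baire$ there is a Borel family $(U_z)$ of unions of components of $\baire\times H$ such that:
\begin{enumerate}
\item if $z\in S$, then $U_z$ has a Borel orientation with all indegrees at most $2$;
\item if $z\notin S$, then $U_z$ has no Borel sinkless orientation.
\end{enumerate}
\end{thm}
\begin{proof}
Let $h_v(n)$ be the largest level of an edge with an endpoint at distance at most $1$ from the $n$-cluster of $v$. Then $h_v$ is nondecreasing, and $h_v$ and $h_{v'}$ eventually agree if $v$ and $v'$ are connected. Let $H_T$ consist of those $v$ such that no branch of $T$ is eventually bounded by $h_v\circ h_v$. This is a union of components, and $H_T=H$ if $T$ is well-founded. The family is Borel: by K\H onig's lemma, $v\in H_T$ iff for every $k$ the tree
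\[\{s\in T:(\forall i<|s|)\;s(i)\leq\max(k,h_v(h_v(i)))\}\]
is finite. By Lemma \ref{lem:amplify}, it remains to orient $H_T$ as in (1), in a Borel way from $b\in[T]$.

Put $n_0=0$ and $n_{k+1}=1+\max(n_k,b(0),\dots,b(n_k))$. Call the $n_k$-cluster of $v$ \emph{sealed} if $h_v(n_k)\leq n_{k+1}$. Every $v\in H_T$ lies in a sealed cluster. Otherwise, whenever $n_k\leq n<n_{k+1}$, we would have
\[h_v(h_v(n))\geq h_v(n_{k+1})>n_{k+2}>b(n).\]

Color an edge red if it leaves some sealed cluster, and blue otherwise. Blue components are finite. An edge which leaves a sealed $n_k$-cluster has level in $(n_k,n_{k+1}]$, and every edge adjacent to it has level at most $n_{k+1}$. So adjacent red edges have the same $k$, and red components are finite too. Orient each red component and each blue component away from its least vertex. Every vertex then has at most one incoming edge of each color.
\end{proof}

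It follows that Corollary \ref{cor:matching} with $d=5$ holds even for hyperfinite forests. Next we place these forests in the unit interval, which we view as part of the first axis of $\R^n$.

\begin{lem}\label{lem:embed}
Let $G$ be a $5$-regular Borel forest with a leveling, and let $(U_z)$ be a Borel family of unions of components. There are Borel families of sets $B_z\subseteq A_z\subseteq[0,1)$ such that:
\begin{enumerate}
\item if $U_z$ has a Borel orientation with all indegrees at most $2$, then $A_z$ and $B_z$ are Borel equidecomposable by translations;
\item if $A_z$ and $B_z$ are Borel equidecomposable by isometries of some Euclidean space containing the line, then $U_z$ has a Borel sinkless orientation.
\end{enumerate}
\end{lem}
\begin{proof}
We draw a subdivision of $F=2^\N\times G$ in the circle $\R/\Z$. The redundant copies $\{u\}\times G$, which we call \emph{fibers}, will let us ignore unintended isometries. Assume the vertices of $G$ lie in $2^\N$, so that a vertex of $F$ is a pair of binary sequences.

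\medskip\noindent\emph{Names.} By recursion on $n$, give each $n$-cluster $C$ of $F$ a \emph{name} in $\N$. Let $C'$ be the $(n+1)$-cluster containing $C$, listed in the Borel order. The name encodes $n$, the first $n$ digits of both coordinates of each member of $C'$, the positions of the members of $C$ in this list, and the names of the $(n-1)$-clusters in $C$. We use a coding in which a name exceeds the names it encodes.

Let $j_0(v)<j_1(v)<\cdots$ be the names of the clusters of $v$, and let $J(v)$ be the set of them. Distinct $n$-clusters in one $(n+1)$-cluster have distinct names. Also, $J(v)$ and $J(v')$ have finite symmetric difference iff $v$ and $v'$ are connected. Indeed, suppose the names agree from level $n$ on. Then the least members of the two $n$-clusters have the same position in every later cluster. So they have the same digits and are equal.

\medskip\noindent\emph{Vertices.} Fix an injective homomorphism $\theta:\Z^3\to\R/\Z$, with image $\Lambda=\{\lambda_0,\lambda_1,\dots\}$. Write $\|\cdot\|$ for distance to $0$ in the circle. Recursively choose integers
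\[m_j\geq j+10+\sum_{i<j}m_i\]
so that the points $\xi_j=\theta(m_j,0,0)$ tend to $0$ very quickly. Precisely, $2\sum_{i>j}\|\xi_i\|$ should be less than every nonzero number $\|\lambda_k-\sum_{i\leq j}c_i\xi_i\|$ with $k\leq j$ and integers $|c_i|\leq2$. If a series $\sum_ic_i\xi_i$ with such coefficients equals $\lambda_k$, then so do all its partial sums from the $k$th on. Hence, for integers $|c_i|\leq 2$,
\begin{equation}\label{eq:independent}
\textstyle\sum_ic_i\xi_i\in\Lambda\quad\Longrightarrow\quad c_i=0\text{ for all but finitely many }i.
\end{equation}

Place $v$ at $\sum_{j\in J(v)}\xi_j$. Each component lands in one coset of $\Lambda$, and by \eqref{eq:independent} different components land in different cosets. Use $\theta$ to identify the coset of a component with $\Z^3$, with any vertex as the origin. Nothing below depends on this choice. Each vertex $v$ then sits at a point $(x_v,0,0)$, where
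\[x_v-x_{v'}=\sum_n\big(m_{j_n(v)}-m_{j_n(v')}\big).\]
Suppose $v$ and $v'$ lie in the same $n$-cluster, in $(n-1)$-clusters with names $j>j'$ respectively. Then $x_v-x_{v'}\geq m_j-\sum_{i<j}m_i\geq n+10$. Thus, within a component:
\begin{quote}
$(\ast)$ The intervals spanned by two disjoint clusters are more than $10$ apart. If they are at most $r+10$ apart, both clusters lie in one $r$-cluster.
\end{quote}

\noindent\emph{Wires.} For an edge $e$ of level $n$, let $k$ encode the name of the $n$-cluster containing $e$ and the positions of the ends of $e$ in it, with $k$ larger than that name. The \emph{height} of $e$ is $\eta=k^2$. Distinct edges of equal height lie in disjoint clusters. Also, the ends of $e$ are at most $\sum_{i<k}m_i$ apart, a bound which depends only on the height.

Number the edges at each vertex from $1$ to $5$. If $e$ is edge $i$ at $v$ and edge $i'$ at $v'$, put $a=x_v+i$ and $a'=x_{v'}+i'$. The \emph{wire} of $e$ is the lattice path made of the five segments
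\[(a,0,0)\to(a,0,\eta)\to(a,\eta,\eta)\to(a',\eta,\eta)\to(a',0,\eta)\to(a',0,0).\]
The middle segment is the \emph{bridge}. The other points are \emph{leg points} at $v$ or $v'$, and we count $v$ itself as a leg point at $v$. Say a point \emph{hangs from} a cluster if it is a vertex of the cluster or lies on the wire of an edge with an end in the cluster. Using the sup norm on $\Z^3$, we claim:
\begin{quote}
$(\ast\ast)$ For each $r$ there is $n$ such that any two points in the drawing of a component which are at most $r$ apart either lie on one wire or hang from one $n$-cluster.
\end{quote}
Let $w,w'$ be such points, not on one wire. If they are leg points at $v$ and $v'$, then $|x_v-x_{v'}|\leq r+5$ and $(\ast)$ applies. If they lie on wires of equal height, then $(\ast)$ applies to the disjoint clusters containing the two edges. In the remaining case one of them, say $w$, is on a bridge of height $\eta$. Either the second coordinate of $w'$ is $0$, or its third coordinate is a square other than $\eta$. Either way $\eta\leq r^2$. So the distance from $w$ to an end of its edge is bounded in terms of $r$. Replace $w$ by that end, and do the same for $w'$ if it is on a bridge. This reduces to the first case with a larger $r$, and proves $(\ast\ast)$.

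The same cases with $r=0$ show that the wires are pairwise disjoint and avoid the vertices. So we have drawn a subdivision of $F$ injectively. Identify $\R/\Z$ with $[0,1)$. Let $A_z$ consist of the vertices and wire points of $2^\N\times U_z$, and let $B_z$ consist of the wire points only. These are Borel families, since injective Borel images are Borel.

\medskip\noindent\emph{Proof of (1).} Use the given orientation in every fiber, and move each wire point one step forward along its wire. At a vertex $v$, this leaves $v$ and the last points of at most two incoming wires. Send these to the first points of distinct outgoing wires at $v$, of which there are at least three. This is a Borel injection $A_z\to B_z$ which moves points by elements of $\theta(\{-5,\dots,5\}^3)$. Each rotation of the circle is a translation of $[0,1)$ in two pieces. Since $B_z\subseteq A_z$, the Schr\"oder--Bernstein argument gives a Borel equidecomposition.

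\medskip\noindent\emph{Proof of (2).} Let $\phi:A_z\to B_z$ be a Borel equidecomposition, and let $g$ be one of its finitely many isometries. If $g$ does not preserve the line, it maps at most one point of the line into the line. Otherwise it acts there as $x\mapsto\pm x+c$. Suppose $g(w)=w'$ with $w,w'\in A_z$, and pick vertices $v,v'$ in their components. Modulo $\Lambda$,
\[c=\sum_j\big(1_{J(v')}(j)\mp1_{J(v)}(j)\big)\xi_j.\]
By \eqref{eq:independent}, $g$ determines this sequence of coefficients up to finitely many terms. If the sequence has finite support, then $g$ is a translation, $c\in\Lambda$, and $w,w'$ are in the same component. If not, its support lies in $J(v)\cup J(v')$ and contains infinitely many names from each, because each set has one name of every level. Names of level $n$ encode $n$ digits of their fiber, so in this case $g$ determines the unordered pair of fibers of $w$ and $w'$.

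So we can fix a fiber which avoids finitely many exceptions, and an $r$, with the following property. In each component of that fiber, $\phi$ maps the points of $A_z$ onto the points of $B_z$, moving each at most $r$ in $\Z^3$.

We finish with a counting argument like one in \cite{CJMST}. Choose one step on the wire of each edge $\{v,v'\}$. Removing it cuts the subdivided component into two sides. Let $\Phi(v,v')$ be the number of points which $\phi$ moves from the side of $v$ to the side of $v'$, minus the number it moves the other way. Both numbers are finite: by $(\ast\ast)$, any such point hangs from the $n$-cluster of $v$ or of $v'$. The five chosen steps around $v$ enclose a finite set with one more point of $A_z$ than of $B_z$. Hence $\sum_{v'}\Phi(v,v')=1$. As $\Phi$ is Borel and antisymmetric, any Borel orientation which directs $v$ to $v'$ whenever $\Phi(v,v')>0$ is sinkless.
\end{proof}

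\begin{thm}\label{thm:equi}
For every $n\geq1$, Borel equidecomposability of bounded Borel subsets of $\R^n$ is $\SI$-complete, both for isometries and for translations.
\end{thm}
\begin{proof}
Apply Lemma \ref{lem:embed} to the family from Theorem \ref{thm:hyperfinite}. If $z\in S$, then $A_z$ and $B_z$ are Borel equidecomposable by translations. If $z\notin S$, they are not Borel equidecomposable by isometries.
\end{proof}

By the axiom of choice, every forest has an orientation with indegrees at most $1$. So all of these pairs are equidecomposable by translations if we allow arbitrary pieces. The complexity comes entirely from asking that the pieces be Borel.

\section{NP-complete local problems}\label{section:local}

In a \textbf{local problem} \cite{NS}, an instance is a graph of bounded degree with input labels from a finite set. A solution is a further finite labeling whose validity can be checked on balls of a fixed radius. Such a problem can restrict its hard constraints to regions which have a distinguished point, and Borel solutions are easy to find on these regions.

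\begin{prop}\label{prop:local}
There is an NP-complete local problem for which every solvable Borel instance has a Borel solution. Its Borel version is $\PI$.
\end{prop}
\begin{proof}
An instance is a graph of degree at most $9$ in which some edges are marked $=$ or $\neq$, and each vertex $v$ may designate one neighbor $p(v)$. A solution assigns one of three colors to each vertex, and declares some vertices and edges \emph{live}, so that:
\begin{enumerate}
\item $v$ is live if $p(v)$ is undefined or live;
\item an edge $\{v,v'\}$ is live if $p(v)=p(v')$ is a live vertex or $\{p(v),p(v')\}$ is a live edge;
\item the colors at the ends of each live marked edge obey the mark.
\end{enumerate}

This problem is in NP. We reduce from $3$-colorability of planar graphs of degree at most $4$, which is NP-complete \cite{GJS}. A subdivision of such a graph can be drawn in polynomial time in a grid of side $2^k$ and polynomial size \cite{Valiant}. On each subdivided edge, mark one grid edge $\neq$ and the others $=$. Add grids of sides $2^{k-1},\dots,2,1$. Join each vertex $v=(i,j)$, except in the last grid, to $p(v)=(\lfloor i/2\rfloor,\lfloor j/2\rfloor)$ in the next grid. Rules (1) and (2) force every grid edge to be live. So this instance is solvable iff the original graph is $3$-colorable.

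Now take a solvable Borel instance. The least live set satisfying (1) and (2) is Borel, and any solution remains one when its live set is shrunk to this set. From each live vertex, iterating $p$ reaches a \emph{root} where $p$ is undefined. By induction, the ends of a live edge have the same root. So (3) splits into independent countable coloring problems, one for each root. Enumerate the vertices with a given root in a Borel way, and take the lexicographically least valid coloring. This is Borel by compactness. Give the remaining vertices a constant color.

Finally, an instance is solvable iff (3) can be satisfied on every finite subset of the least live set. This is a $\PI$ condition on its code.
\end{proof}

\end{document}
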